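\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,enumerate}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\vp}{\varphi}
\newcommand{\rt}{\rightarrow}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\Ass}{\operatorname{Ass}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\height}{\operatorname{height}}
\newcommand{\ann}{\operatorname{ann}}
\newcommand{\cd}{\operatorname{cd}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
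\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{s}[theorem]{}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Koszul homology on arbitrary sequences]{Koszul homology of $F$-finite modules on arbitrary sequences and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a regular ring of characteristic $p>0$, let $\M$ be an $F_R$-finite module and let $\ff=f_1,\ldots,f_r$ be arbitrary elements of $R$. We show that the Koszul homology module $H_i(\ff;\M)$, with its natural Frobenius action, is $F_{R/(\ff)}$-finite if and only if it is generated by the image of this action, and that this is an open condition. This extends a theorem of Puthenpurakal from sequences of variables to all sequences. We also show that $H_i(\ff;\M)$ always has closed support, which answers a question of Gintz and Zhang. We give three applications in characteristic $p$. Local cohomology modules of complete intersections of any codimension have closed support. Cohomological dimension is upper semicontinuous over every Noetherian ring. Local cohomology has closed support over excellent rings of dimension at most four and over local rings of dimension at most five, so the counterexamples of Bhatt and Ma have the least possible dimensions.
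\end{abstract}

\maketitle

\section{Introduction}
Let $R$ be a polynomial ring or a power series ring in $Y_1,\ldots,Y_d$ over an infinite field of characteristic $p>0$, and let $\M$ be an $F_R$-finite module as defined by Lyubeznik \cite{Lyu}. Puthenpurakal \cite[1.1]{P} proved that the modules $H_i(Y_1,\ldots,Y_r;\M)$ are $F$-finite over $R/(Y_1,\ldots,Y_r)$; he also allows a polynomial ring over the power series ring. It is natural to replace the variables by arbitrary elements $\ff=f_1,\ldots,f_r$ of an arbitrary regular ring. If $\ff$ is a regular sequence with regular quotient then the same conclusion can be extracted from the theory of unit complexes, see \cite{EK} and \cite[Section 11]{BL}. If the quotient is singular then it can fail, see \ref{node}. In that case it was not even known whether $H_i(\ff;\M)$ has closed support, which is the simplest consequence of $F$-finiteness. For $r=1$ closedness goes back to Hochster and N\'u\~nez-Betancourt \cite{HNB} and to Katzman and Zhang \cite{KZ}. Gintz and Zhang proved it for $i=0,r$ and for $r=2$, see \cite[4.1, 5.1]{GZ}, and asked in \cite[4.2]{GZ} whether it holds for every regular sequence. In this paper we determine, for every sequence, exactly where the Koszul homology is $F$-finite, and we prove that its support is always closed.

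\begin{s}\label{setup}\emph{Setup:}
All commutative rings from now on are Noetherian of prime characteristic $p$. Let $R$ be a regular ring, let $\ff=f_1,\ldots,f_r$ be any elements of $R$ and set $\ov R=R/(\ff)$. An $F_R$-module $(\M,\theta)$ has the Frobenius action $\vp(m)=\theta^{-1}(1\otimes m)$. The formula
\[
\vp(e_{l_1}\wedge\cdots\wedge e_{l_i}\otimes m)=(f_{l_1}\cdots f_{l_i})^{p-1}\,e_{l_1}\wedge\cdots\wedge e_{l_i}\otimes\vp(m)
\]
then defines a Frobenius action on the $\ov R$-module $H_i(\ff;\M)$. Lyubeznik's definition of an $F$-finite module makes sense over $\ov R$ even if this ring is singular, see \ref{ffinite}. When we call $H_i(\ff;\M)$ an $F_{\ov R}$-finite module we always refer to the action above.
\end{s}

Our main result is the following.

\begin{theorem}\label{main}
(notation as in \ref{setup}). Let $\M$ be an $F_R$-finite module. Set
\[
H_i=H_i(\ff;\M)\qquad\text{and}\qquad W_i=\Supp\big(H_i/R\vp(H_i)\big).
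\]
Then the following hold for every $i$.
\begin{enumerate}[\rm (1)]
\item $H_i$ is $F_{\ov R}$-finite if and only if $H_i=R\vp(H_i)$. The set $W_i$ is closed, and for a prime $P\supseteq(\ff)$ the module $(H_i)_P$ is $F_{\ov R_P}$-finite if and only if $P\notin W_i$.
\item $W_i\subseteq\Supp H_i\cap\Supp H_{i-1}$. If $\ff$ is a regular sequence then $W_i$ is also contained in the singular locus of $\ov R$.
\item $\Supp H_i$ is closed.
\item Only finitely many associated primes of $H_i$ lie outside $W_{i+1}$.
\end{enumerate}
\end{theorem}

If $\ff$ is a regular sequence and $\ov R$ is regular then every $W_i$ is empty by (2), so every $H_i$ is $F_{\ov R}$-finite by (1). Thus Theorem \ref{main} contains \cite[1.1]{P}. Part (3) answers the question of Gintz and Zhang, and it does not need $\ff$ to be a regular sequence. Parts (1), (2) and (4) immediately give the next result, in which $\ov R$ may have arbitrary singularities.

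\begin{corollary}\label{cor}
(notation as in \ref{main}). If $H_{i-1}=0$ then $H_i$ is $F_{\ov R}$-finite. If $H_{i+1}=0$ then $\Ass H_i$ is a finite set.
\end{corollary}

Our applications concern the question of Huneke and Lyubeznik whether local cohomology modules have closed support, see \cite{HKM}. Bhatt and Ma \cite{BM} recently showed that the answer is negative in general, in every characteristic.

\begin{s}\textbf{Application-I:} \emph{Complete intersections.}
For these rings the question was left open, see \cite[Question 2]{Ho} and \cite{CL}. In characteristic $p$ it was settled for hypersurfaces in \cite{HNB}, \cite{KZ} and in codimension two in \cite[1.2]{GZ}. In higher codimension Canton and Lewis \cite{CL} have results under additional vanishing hypotheses. We treat all codimensions.
\end{s}

\begin{theorem}\label{ci}
Let $I$ be an ideal in a ring $S$ of characteristic $p$ and let $i\geq0$.
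\begin{enumerate}[\rm (1)]
\item Suppose that $S$ is locally a complete intersection, and that $S$ is either local or a quotient of a regular ring. Then $\Supp H^i_I(S)$ is closed.
\item Suppose that $S$ is the quotient of a regular ring by a regular sequence. Then $H^i_I(S)$ is $F_S$-finite if and only if it is generated by the image of its Frobenius action; this is the case when $H^{i+1}_I(S)=0$. Only finitely many associated primes of $H^i_I(S)$ lie outside $\Supp H^{i-1}_I(S)$.
\end{enumerate}
\end{theorem}

\begin{s}\textbf{Application-II:} \emph{Cohomological dimension.}
For an $S$-module $N$ set $\cd(I,N)=\sup\{n\mid H^n_I(N)\neq0\}$. One step in the proof of Theorem \ref{main} works over every ring and gives the following.
\end{s}

\begin{theorem}\label{cd}
Let $I$ be an ideal in a ring $S$ of characteristic $p$ and let $N$ be a finitely generated $S$-module. Then $\bigcup_{n\geq i}\Supp H^n_I(N)$ is closed for every $i$. Equivalently, $P\mapsto\cd(I_P,N_P)$ is upper semicontinuous on $\Spec S$. In particular $H^c_I(N)$ has closed support for $c=\cd(I,N)$.
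\end{theorem}

The last assertion was known when $c\leq2$ (in any characteristic) by \cite{HKM}, and when $I$ is generated by $c$ elements by an argument of Lyubeznik, see \cite{Ka2}.

\begin{s}\textbf{Application-III:} \emph{Rings of small dimension.}
Local cohomology is known to have closed support over rings of dimension at most three and over local rings of dimension at most four, see \cite{HKM} and \cite[1.4]{BM}. Over every field Bhatt and Ma have a finitely generated counterexample of dimension five and a local one of dimension six. In \cite[1.4]{BM} they raise the two remaining cases, and single out the existence of a five-dimensional local example as the main question. In characteristic $p$ there is no such example.
\end{s}

\begin{theorem}\label{small}
Let $S$ be a ring of characteristic $p$ which is either
\begin{enumerate}[\rm (i)]
\item excellent of dimension at most four, or
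\item local of dimension at most five.
\end{enumerate}
Then $\Supp H^i_I(N)$ is closed for every ideal $I$, every finitely generated $S$-module $N$ and every $i$.
\end{theorem}

Our proofs depend on the Frobenius, and we have no answer to the following.

\begin{question}
Does Theorem \ref{main}(3) hold for holonomic $D$-modules over a polynomial ring in characteristic zero?
\end{question}

\begin{remark}
Several ideas that we use come from earlier work. Studying the derived base change of an $F$-finite module as a complex over the skew polynomial ring is the approach of Emerton and Kisin \cite{EK} and of Bhatt and Lurie \cite[Section 11]{BL}. Lemma \ref{model} and Proposition \ref{top}(c) belong to their theory, and we prove them only to be self-contained. Deducing closed support from finite generation over that ring (Lemma \ref{fg}) is the method of \cite{HNB} and \cite{CL}. Both \cite{P} and \cite{GZ} treat $(\ff)$-torsion modules separately. Our main new step is Lemma \ref{key}, which replaces the torsion submodule by a truncation of the \v Cech complex and thereby reduces an arbitrary Koszul degree to a top degree. Its proof resembles that of Grothendieck's theorem on cohomology and base change, and it is related in spirit to the rigidity theorem of Avramov and Miller \cite{AM}.
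\end{remark}

The paper is arranged as follows. Section two fixes notation and recalls known facts. Section three gives a criterion for $F$-finiteness over a singular ring. Section four deals with the top Koszul cohomology module, and section five contains the proof of Theorem \ref{main}. Two examples in section six show that the exceptional sets in Theorem \ref{main} are needed. Sections seven, eight and nine contain the three applications.

\section{Preliminaries}
Complexes are indexed cohomologically. For a complex $X$ we write $\tau^{\leq j}X$ for the subcomplex $\cdots\rt X^{j-1}\rt\ker d^j\rt0$.

\begin{s}\label{supp}\emph{Supports.}
The support of a module is stable under specialization. So it is closed if and only if it has finitely many minimal elements. This can be checked on a finite affine open cover, or after a faithfully flat extension of rings.
\end{s}

\begin{s}\label{action}\emph{Frobenius actions.}
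Let $S$ be a ring and let $F_S$ denote base change along its Frobenius endomorphism. This functor is right exact. If $S$ is regular then it is exact \cite{Ku}. A Frobenius action on an $S$-module $N$ is an additive map $\vp\colon N\rt N$ with $\vp(sx)=s^p\vp(x)$. Equivalently, $N$ is a left module over the skew polynomial ring $S[\vp]=\bigoplus_{e\geq0}S\vp^e$, in which $\vp s=s^p\vp$. An action gives an $S$-linear map
\[
\lambda_N\colon F_S(N)\rt N,\qquad s\otimes x\mapsto s\vp(x).
\]
Its image is $S\vp(N)$, the submodule generated by $\vp(N)$. We call $N$ \emph{unit} if $\lambda_N$ is bijective.

If $T$ is an $S$-algebra then $T\otimes_SN$ has the action $\vp(t\otimes x)=t^p\otimes\vp(x)$. We have $T\otimes_SS[\vp]=T[\vp]$ and $\lambda_{T\otimes N}=T\otimes\lambda_N$. In particular the formation of $N/S\vp(N)$ commutes with localization.
\end{s}

\begin{s}\label{ffinite}\emph{$F$-finite modules.}
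For an $S$-linear map $\beta\colon L\rt F_S(L)$ set
\[
\G(\beta)=\varinjlim\big(L\xrightarrow{\beta}F_S(L)\xrightarrow{F_S(\beta)}F_S^2(L)\rt\cdots\big).
\]
The maps $F^e_S(L)\rt F^{e+1}_S(L)$, $x\mapsto1\otimes x$, make $\G(\beta)$ a unit $S[\vp]$-module. An $S[\vp]$-module is \emph{$F_S$-finite} if it is isomorphic to some $\G(\beta)$ with $L$ finitely generated over $S$. For regular $S$ this is \cite[2.1]{Lyu}, with $\theta=\lambda^{-1}$.

Note that $S[\vp]\otimes_SL=\bigoplus_{e\geq0}F^e_S(L)$. So the usual presentation of a direct limit is an exact sequence of $S[\vp]$-modules
\[
0\rt S[\vp]\otimes_SL\xrightarrow{\ \partial\ }S[\vp]\otimes_SL\rt\G(\beta)\rt0,\tag{$\dagger$}
\]
where $\partial(x)=x-F^e_S(\beta)(x)$ for $x\in F^e_S(L)$. In particular an $F_S$-finite module is finitely generated over $S[\vp]$.
\end{s}

\begin{s}\label{facts}
Let $R$ be regular. We use the following results from \cite[2.8, 2.9, 2.12]{Lyu}.
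\begin{enumerate}[\rm (a)]
\item Finite direct sums of $F_R$-finite modules, and kernels and cokernels of $R[\vp]$-linear maps between them, are $F_R$-finite.
\item If $\M$ is $F_R$-finite then so is $\M_g$ for $g\in R$, and $\M_P$ is $F_{R_P}$-finite for every prime $P$.
\item An $F_R$-finite module has finitely many associated primes.
\end{enumerate}
In a complex of $F_R$-finite modules the differentials are required to commute with $\vp$. An example is the \v Cech complex $\check C(\mathbf a)=\bigotimes_l(R\rt R_{a_l})$ on a sequence $\mathbf a$ in $R$.
\end{s}

\begin{s}\label{koszul}\emph{Koszul complexes.}
In this paragraph $R$ need not be regular. Let $K(\ff)=\bigotimes_l(R\xrightarrow{f_l}R)$, placed in degrees $0,\ldots,r$. It has a basis $e_U$, indexed by the subsets $U\subseteq\{1,\ldots,r\}$, with $\deg e_U=|U|$. For a complex $X$ of $R$-modules set $K(\ff;X)=K(\ff)\otimes_RX$. Its cohomology modules $H^j(\ff;X)$ are annihilated by $(\ff)$. For a module $X$ we have $H^j(\ff;X)=H_{r-j}(\ff;X)$.

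Put $g_U=\prod_{l\notin U}f_l$. For $q=p^e$ write $\ff^q=f_1^q,\ldots,f_r^q$. There is a map of complexes
\[
\pi_q\colon K(\ff^q;X)\rt K(\ff;X),\qquad e_U\otimes x\mapsto g_U^{q-1}e_U\otimes x.
\]
If $X$ is a complex of $R[\vp]$-modules then so is $K(\ff;X)$, with
\[
\vp(e_U\otimes x)=g_U^{p-1}e_U\otimes\vp(x).
\]
This action is functorial in $X$. For a module it is the action of \ref{setup}, since the self-duality of the Koszul complex replaces $U$ by its complement.
\end{s}

\begin{lemma}\label{onto}
Let $X$ be a complex of $R[\vp]$-modules and set $H=H^j(\ff;X)$. If $H=R\vp(H)$ then $H^j(\pi_q)$ is surjective for every $q=p^e$.
\end{lemma}
\begin{proof}
Let $z=\sum e_U\otimes x_U$ be a cycle of $K(\ff;X)$. Then $\sum e_U\otimes\vp^e(x_U)$ is a cycle of $K(\ff^q;X)$, and $\pi_q$ maps it to $\vp^e(z)$. So the image of $H^j(\pi_q)$ contains $R\vp^e(H)$. As $R\vp^{e+1}(H)=R\vp^e(R\vp(H))=R\vp^e(H)$, we have $R\vp^e(H)=H$ for all $e$.
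\end{proof}

\section{$F$-finite modules over singular rings}
Here $S$ is an arbitrary ring. The first lemma is well known.

\begin{lemma}\label{fg}
A finitely generated $S[\vp]$-module $N$ has closed support in $\Spec S$.
\end{lemma}
\begin{proof}
Let $N_0$ be a finitely generated $S$-submodule which generates $N$ over $S[\vp]$. Then $(N_0)_P$ generates $N_P$ over $S_P[\vp]$ for each prime $P$. So $\Supp N=\Supp N_0$.
\end{proof}

Since $F_S$ need not be exact, the usual construction of a root is not available. We use the following substitute.

\begin{lemma}\label{fp}
A finitely presented unit $S[\vp]$-module is $F_S$-finite.
\end{lemma}
\begin{proof}
Claim: If $N$ is finitely generated over $S[\vp]$ and $N=S\vp(N)$, then $N$ is a quotient of $\G(\beta)$ for some $\beta\colon L\rt F_S(L)$ with $L$ free of finite rank.

Let $N_0$ be as in the previous proof. Then $N=S\vp(N)=\sum_{e\geq1}S\vp^e(N_0)$. So $N_0\subseteq\sum_{e=1}^tS\vp^e(N_0)$ for some $t\geq 1$. The finitely generated $S$-module $N_1=\sum_{e=0}^{t-1}S\vp^e(N_0)$ therefore satisfies $N_1\subseteq S\vp(N_1)$. Choose $u\colon L\rt N$ with image $N_1$, where $L$ is free of finite rank. The image of $\lambda_N\circ F_S(u)$ is $S\vp(N_1)$. So there is $\beta\colon L\rt F_S(L)$ with $u=\lambda_N\circ F_S(u)\circ\beta$. This equation says that the surjection $S[\vp]\otimes_SL\rt N$ induced by $u$ vanishes on the image of $\partial$ in $(\dagger)$. The Claim follows.

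Now let $N$ be finitely presented and unit. The Claim gives an exact sequence
\[
0\rt N'\rt\G(\beta)\rt N\rt0.
\]
As $\G(\beta)$ is finitely generated and $N$ is finitely presented, $N'$ is finitely generated over $S[\vp]$. As $F_S$ is right exact and both $\G(\beta)$ and $N$ are unit, $\lambda_{N'}$ is surjective. So the Claim applies to $N'$. Thus $N$ is the cokernel of an $S[\vp]$-linear map $h\colon\G(\beta')\rt\G(\beta)$, where $\beta'\colon L'\rt F_S(L')$ and $L'$ is free of finite rank.

The map $L'\rt\G(\beta)$ induced by $h$ lifts to $h_0\colon L'\rt F^e_S(L)$ for some $e$. Since $h$ commutes with $\vp$, the two maps
\[
F_S(h_0)\circ\beta',\quad F^e_S(\beta)\circ h_0\ \colon L'\rt F_S^{e+1}(L)
\]
become equal in $\G(\beta)$. After increasing $e$ we may assume that they are equal. Then $F^e_S(\beta)$ induces a map $\gamma\colon\coker h_0\rt F_S(\coker h_0)$, and $h$ is the direct limit of the maps $F^n_S(h_0)$. Right exactness of $F_S$ gives $N\cong\G(\gamma)$.
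\end{proof}

\section{The top Koszul cohomology module}
In this section we prove the $F$-finiteness assertion of Theorem \ref{main} for the highest non-vanishing Koszul cohomology. For the next section it is essential to do this for complexes.

\begin{s}\label{complex}\emph{Setup:}
Let $R$, $\ff$ and $\ov R$ be as in \ref{setup} and let $\C$ be a bounded complex of $F_R$-finite modules. A \emph{free model} of a complex $X$ of $R[\vp]$-modules is an $R[\vp]$-linear quasi-isomorphism $G\rt X$, where $G$ is a bounded above complex of finitely generated free $R[\vp]$-modules. Each $G^n$ is then also free over $R$.
\end{s}

\begin{lemma}\label{model}
(notation as in \ref{complex}). The complex $\C$ has a free model.
\end{lemma}
\begin{proof}
If two terms of a short exact sequence of complexes have free models then so does the third. Indeed, a morphism in the derived category between bounded above complexes of free modules is given by a map of complexes, and we take a shift of its mapping cone. By induction on the length of $\C$ we may therefore assume that $\C$ is a single module $\G(\beta)$, with $\beta\colon L\rt F_R(L)$ and $L$ finitely generated. By $(\dagger)$ it suffices to find a free model of $R[\vp]\otimes_RL$. The functor $R[\vp]\otimes_R-=\bigoplus_eF_R^e$ is exact because $R$ is regular. We apply it to a resolution of $L$ by finitely generated free $R$-modules.
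\end{proof}

\begin{proposition}\label{top}
(notation as in \ref{complex}). Let $G\rt\C$ be a free model and let $S$ be an $R$-algebra. Set $G_S=S\otimes_RG$ and $T^n=H^n(G_S)$. Fix $j$.
\begin{enumerate}[\rm (a)]
\item If $T^n=0$ for all $n>j$ then $T^j$ is $F_S$-finite.
\item $\bigcup_{n\geq j}\Supp_ST^n$ is closed.
\item If $S$ is regular then $T^j$ is unit.
\end{enumerate}
\end{proposition}
\begin{proof}
As $F_R$ is exact and the terms of $\C$ are unit, $\lambda_G\colon F_R(G)\rt G$ is a quasi-isomorphism. Both sides are bounded above complexes of free $R$-modules, so it is a homotopy equivalence over $R$. Hence $\lambda_{G_S}=S\otimes\lambda_G$ is a quasi-isomorphism. Thus in the factorization
\[
\lambda_{T^j}\colon F_S(T^j)\xrightarrow{\ \kappa\ }H^j(F_S(G_S))\rt T^j
\]
the second map is bijective. If $S$ is regular then $F_S$ is exact and $\kappa$ is bijective too. This proves (c).

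(a) Let $Z$ be the module of cycles in $G_S^j$. The sequence
\[
0\rt Z\rt G_S^j\rt G_S^{j+1}\rt\cdots
\]
is exact and has finitely many non-zero terms, and each $G_S^n$ is a finitely generated free $S[\vp]$-module. So it splits. It follows that $Z$ is a finitely generated projective $S[\vp]$-module, and that $G_S$ is the direct sum of $\tau^{\leq j}G_S$ and a contractible complex. Hence $T^j=\coker(G_S^{j-1}\rt Z)$ is finitely presented over $S[\vp]$, and $\kappa$ is bijective by right exactness of $F_S$. Now apply Lemma \ref{fp}.

(b) Call this set $\Sigma_j$. It is empty for $j\gg0$, and we argue by descending induction on $j$. Assume that $\Sigma_{j+1}$ is closed and let $P\notin\Sigma_j$. Choose $g\in S\setminus P$ such that $\Spec S_g$ does not meet $\Sigma_{j+1}$. By (a), applied to the $R$-algebra $S_g$, the module $T^j_g$ is $F_{S_g}$-finite. By Lemma \ref{fg} its support is closed in $\Spec S_g$. As this support does not contain $P$, some open neighbourhood of $P$ misses $\Sigma_j$.
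\end{proof}

We transfer this result to Koszul cohomology.

\begin{corollary}\label{topk}
(notation as in \ref{complex}). Fix $j$.
\begin{enumerate}[\rm (a)]
\item If $H^n(\ff;\C)=0$ for all $n>j$ then $H^j(\ff;\C)$ is $F_{\ov R}$-finite.
\item $\bigcup_{n\geq j}\Supp H^n(\ff;\C)$ is closed.
\item If $\ff$ is a regular sequence and $\ov R$ is regular then $H^j(\ff;\C)$ is a unit $\ov R[\vp]$-module.
\end{enumerate}
\end{corollary}
\begin{proof}
We use the notation of Proposition \ref{top} with $S=\ov R$. The augmentation $K(\ff)\rt\ov R[-r]$ is surjective; let $K'$ be its kernel. The maps
\[
K(\ff;\C)\longleftarrow K(\ff;G)\longrightarrow\ov R[-r]\otimes_RG
\]
commute with $\vp$. The left one is a quasi-isomorphism, and the right one is surjective with kernel $K'\otimes_RG$. They induce $\ov R[\vp]$-linear maps
\[
\epsilon^n\colon H^n(\ff;\C)\rt T^{n-r}.
\]
If $\ff$ is a regular sequence then $K'$ is exact. So every $\epsilon^n$ is bijective, and (c) follows from \ref{top}(c).

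In general set $t=\sup\{n\mid T^n\neq0\}$, possibly $-\infty$. The bounded above complex $G_{\ov R}$ of free $\ov R$-modules is split exact in degrees $>t$. So $H^n(N\otimes_RG)=0$ for every $\ov R$-module $N$ and all $n>t$. The cohomology modules of $K'$ are $\ov R$-modules, and they vanish in degrees $\geq r$. Filtering $K'$ by its truncations we get $H^n(K'\otimes_RG)=0$ for $n\geq t+r$. Thus $\epsilon^n$ is bijective for $n\geq t+r$. In particular
\[
\sup\{n\mid H^n(\ff;\C)\neq0\}=t+r.
\]
Now (a) follows from \ref{top}(a). Applying the last equality over each $R_P$ we see that the set in (b) is $\bigcup_{n\geq j-r}\Supp T^n$. This is closed by \ref{top}(b).
\end{proof}

\section{Proof of Theorem \ref{main}}
We prove the theorem in the following form, which allows complexes. Theorem \ref{main} is the case where $\C=\M$ and $j=r-i$.

\begin{theorem}\label{body}
(notation as in \ref{complex}). Set $H^j=H^j(\ff;\C)$ and $W^j=\Supp(H^j/R\vp(H^j))$. Then the following hold for every $j$.
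\begin{enumerate}[\rm (1)]
\item $H^j$ is $F_{\ov R}$-finite if and only if $H^j=R\vp(H^j)$. The set $W^j$ is closed, and for a prime $P\supseteq(\ff)$ the module $H^j_P$ is $F_{\ov R_P}$-finite if and only if $P\notin W^j$.
\item $W^j\subseteq\Supp H^j\cap\Supp H^{j+1}$. If $\ff$ is a regular sequence then $W^j$ is also contained in the singular locus of $\ov R$.
\item $\Supp H^j$ is closed.
\item Only finitely many associated primes of $H^j$ lie outside $W^{j-1}$.
\end{enumerate}
\end{theorem}

The reduction to the previous section rests on the next lemma. It involves neither a Frobenius action nor any finiteness condition on the modules.

\begin{lemma}\label{key}
Let $X$ be a bounded complex of $R$-modules. Set $Y=\check C(\ff)\otimes_RX$ and fix $j$.
\begin{enumerate}[\rm (a)]
\item The natural map $\tau^{\leq j}Y\rt X$ induces an isomorphism $H^j(\ff;\tau^{\leq j}Y)\cong H^j(\ff;X)$.
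\item We have $H^n(\ff;\tau^{\leq j}Y)=0$ for all $n>j$ under either of the following assumptions:
\begin{enumerate}[\rm (i)]
\item $H^j(\pi_q)\colon H^j(\ff^q;X)\rt H^j(\ff;X)$ is surjective for every $q=p^e$;
\item $H^{j+1}(\ff;X)=0$.
\end{enumerate}
\end{enumerate}
\end{lemma}

We first deduce the theorem and prove the lemma afterwards.

\begin{proof}[Proof of Theorem \ref{body}]
Set $\Y=\check C(\ff)\otimes_R\C$ and $\D_j=\tau^{\leq j}\Y$. By \ref{facts} these are bounded complexes of $F_R$-finite modules, and the map $\D_j\rt\C$ commutes with $\vp$. So by \ref{key}(a) we have an isomorphism of $\ov R[\vp]$-modules
\[
H^j(\ff;\D_j)\cong H^j.\tag{$*$}
\]
Set
\[
V^j=\bigcup_{n>j}\Supp H^n(\ff;\D_j).
\]
This set is closed by \ref{topk}(b).

(1) Claim: The following assertions are equivalent:
\begin{enumerate}[\rm (A)]
\item $V^j=\emptyset$.
\item $H^j$ is $F_{\ov R}$-finite.
\item $W^j=\emptyset$.
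\end{enumerate}
(A) $\implies$ (B) follows from $(*)$ and from \ref{topk}(a) applied to $\D_j$. (B) $\implies$ (C) holds because $F_{\ov R}$-finite modules are unit. (C) $\implies$ (A) follows from Lemma \ref{onto} and case (i) of \ref{key}(b). This proves the Claim.

All the constructions above commute with localization. So we may apply the Claim over $R_P$ for a prime $P\supseteq(\ff)$. We get that $P\notin V^j$ if and only if $H^j_P$ is $F_{\ov R_P}$-finite, if and only if $P\notin W^j$. Every prime in $V^j$ or in $W^j$ contains $(\ff)$. So $W^j=V^j$, and (1) is proved.

(2) Clearly $W^j\subseteq\Supp H^j$. If $H^{j+1}_P=0$ then $P\notin V^j$ by case (ii) of \ref{key}(b), applied over $R_P$. If $\ff$ is a regular sequence and $\ov R_P$ is regular then $H^j_P$ is unit by \ref{topk}(c), so $P\notin W^j$.

(3) We have $V^j=W^j\subseteq\Supp H^j$. So by $(*)$
\[
\Supp H^j=\Supp H^j\cup V^j=\bigcup_{n\geq j}\Supp H^n(\ff;\D_j).
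\]
The last set is closed by \ref{topk}(b).

(4) The only cohomology of $\D_j/\D_{j-1}$ is the $F_R$-finite module $\N=H^j(\Y)$, in degree $j$. Using $(*)$ we get an exact sequence
\[
H^j(\ff;\D_{j-1})\rt H^j\rt(0:_\N(\ff))\rt H^{j+1}(\ff;\D_{j-1}).
\]
The two outer modules are supported in $V^{j-1}=W^{j-1}$. So every associated prime of $H^j$ outside $W^{j-1}$ belongs to $\Ass\N$. This set is finite by \ref{facts}(c).
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
(a) The map $Y\rt X$ is surjective, and each term of its kernel is a direct sum of modules on which some $f_l$ acts bijectively. So $K(\ff;Y)\rt K(\ff;X)$ is a quasi-isomorphism. The complex $Y/\tau^{\leq j}Y$ has no cohomology in degrees $\leq j$. As $K(\ff)$ is a finite free complex in non-negative degrees, the same is true of $K(\ff;Y/\tau^{\leq j}Y)$. The long exact sequence now gives (a).

(b) Let $A=\mathbb F_p[t_1,\ldots,t_r]$ and $\n=(t_1,\ldots,t_r)$, and map $A$ to $R$ by $t_l\mapsto f_l$. The assumptions and the conclusion depend only on $X$ as a complex of $A$-modules. So we may assume that $R=A$ and $\ff=\mathbf t=t_1,\ldots,t_r$.

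Let $X\rt J$ be a minimal injective resolution. This is a quasi-isomorphism to a bounded below complex of injective $A$-modules in which $\ker d^n$ is essential in $J^n$ for every $n$; for its existence see \cite[Appendix B]{Kr}. Set $E=\Gamma_\n(J)$. This is again a complex of injective modules, and we have quasi-isomorphisms
\[
Y\longrightarrow\check C(\mathbf t)\otimes_AJ\longleftarrow E.
\]
So it suffices to show that $H^n(\mathbf t;\tau^{\leq j}E)=0$ for $n>j$.

For a bounded below complex $B$ of injective $A$-modules and for $q=p^e$, $e\geq 0$, let $B_q$ be the subcomplex $(0:_B(\mathbf t^q))$. As $\mathbf t^q$ is a regular sequence in $A$, its Koszul cohomology on an injective module is concentrated in degree zero. Hence
\[
B_q\rt K(\mathbf t^q;B),\quad x\mapsto e_\emptyset\otimes x,\quad\text{is a quasi-isomorphism.}\tag{$**$}
\]
The map $\pi_q$ restricts to the map $B_q\rt B_1$ given by multiplication by $\delta=(t_1\cdots t_r)^{q-1}$. An essential submodule contains every simple submodule. So the differential of $J_1$ is zero, and $H^n(\mathbf t;X)=J_1^n$ for all $n$.

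Claim: The differential $E^j\rt E^{j+1}$ is zero.

Assume (ii). Then $J_1^{j+1}=0$. A non-zero $\n$-torsion module contains a non-zero element annihilated by $\n$. So $E^{j+1}=0$ and the Claim holds.

Assume (i). Fix $q$ and let $Z$ be the module of cycles in $J^j_q$. Since $J_1$ has zero differential, (i) says that $\delta Z=J^j_1$. The module $J^j_q$ is injective over the Artinian Gorenstein local ring $\Lambda=A/(\mathbf t^q)$, so it is a free $\Lambda$-module. The annihilator of $\delta$ in $\Lambda$ is $\n\Lambda$. So the kernel of $\delta$ on $J^j_q$ is $\n J^j_q$. If $x\in J^j_q$ then $\delta x\in J^j_1=\delta Z$, and therefore $x\in Z+\n J^j_q$. Thus $J^j_q=Z+\n J^j_q$. As $\n\Lambda$ is nilpotent we get $J^j_q=Z$. The Claim follows because $E^j=\bigcup_qJ^j_q$.

By the Claim, $B=\tau^{\leq j}E$ is the complex $\cdots\rt E^{j-1}\rt E^j\rt0$, all of whose terms are injective. By $(**)$ we get $H^n(\mathbf t;B)=H^n(B_1)=0$ for $n>j$.
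\end{proof}

\section{Two examples}
Let $k$ be a field of characteristic $p$. The first example shows that $W_i$ can be non-empty for a regular sequence, and that choosing another Frobenius action does not help.

\begin{example}\label{node}
Let $R=k[x,y]$, $f=xy$ and $\M=R_x/R$. As $y$ is $\M$-regular, $H_1(f;\M)=(0:_\M x)$. This module is generated by the class $u$ of $1/x$ and is isomorphic to $\ov R/(x)$. The action of \ref{setup} sends $u$ to the class of $(xy)^{p-1}/x^p$, which is $y^{p-1}u$. So $W_1=\{(x,y)\}$, the whole singular locus of $\ov R$. The module $F_{\ov R}(H_1(f;\M))\cong\ov R/(x^p)$ is not annihilated by $x$. So $H_1(f;\M)$ is not unit for any Frobenius action.
\end{example}

The second example shows that $W_{i+1}$ cannot be omitted from Theorem \ref{main}(4).

\begin{example}
Let $R=k[s,t,x,y,u,v]$, $f=sx^2v^2-(t+s)xyuv+ty^2u^2$ and $\M=H^2_{(u,v)}(R)$. Then $H_0(f;\M)=H^2_{(u,v)}(\ov R)$. Katzman \cite{Ka1} proved that this module has infinitely many associated primes.
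\end{example}

\section{Application-I}
Here we apply Theorem \ref{body} to a \v Cech complex.

\begin{proof}[Proof of Theorem \ref{ci}]
First let $S=R/(\ff)$, where $R$ is regular and $\ff=f_1,\ldots,f_r$ is a regular sequence. Lift generators of $I$ to a sequence $\mathbf a$ in $R$ and let $\C=\check C(\mathbf a)$. This is a bounded complex of flat $F_R$-finite modules. So the augmentation
\[
K(\ff;\C)\rt S[-r]\otimes_R\C
\]
is a quasi-isomorphism, and it commutes with $\vp$. Hence $H^{i+r}(\ff;\C)\cong H^i_I(S)$ as $S[\vp]$-modules, where $H^i_I(S)$ has its usual Frobenius action. By \ref{body}(3) this module has closed support. By \ref{body}(2) we have $W^{i+r}\subseteq\Supp H^{i+1}_I(S)$ and $W^{i+r-1}\subseteq\Supp H^{i-1}_I(S)$. So assertion (2) follows from parts (1) and (4) of Theorem \ref{body}.

To prove (1) we use that a quotient of a regular local ring is a complete intersection if and only if the defining ideal is generated by a regular sequence \cite[2.3.3]{BH}. If $S$ is local then by Cohen's theorem $\wh S$ has the form treated above, and we conclude by \ref{supp}. Suppose $S=R/\mathfrak a$ with $R$ regular, and let $P\supseteq\mathfrak a$ be a prime. Then $\mathfrak aR_P$ is generated by a regular sequence, and so is $\mathfrak aR_g$ for some $g\notin P$. Thus $\Spec S$ is covered by finitely many affine open sets of the form treated above, and again we conclude by \ref{supp}.
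\end{proof}

\section{Application-II}
This application needs only Proposition \ref{top}.

\begin{proof}[Proof of Theorem \ref{cd}]
The cohomological dimension of a finitely generated module with respect to an ideal depends only on the support of the module \cite[2.2]{DNT}. Applying this at each prime, we see that the set $\bigcup_{n\geq i}\Supp H^n_I(N)$ does not change when $N$ is replaced by $S/\ann N$. Replacing $S$ by this ring we may assume that $N=S$.

Let $I=(a_1,\ldots,a_m)$ and let $R=\mathbb F_p[z_1,\ldots,z_m]$. Make $S$ an $R$-algebra by $z_l\mapsto a_l$. Let $\C=\check C(z_1,\ldots,z_m)$ and choose a free model $G\rt\C$. Both $G$ and $\C$ are bounded above complexes of flat $R$-modules. So
\[
H^n(S\otimes_RG)\cong H^n(S\otimes_R\C)=H^n_I(S).
\]
The theorem now follows from \ref{top}(b).
\end{proof}

\section{Application-III}
We deduce Theorem \ref{small} from the following local statement.

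\begin{lemma}\label{three}
Let $S$ be an excellent ring of characteristic $p$, let $I$ be an ideal and let $N$ be a finitely generated $S$-module. Let $P$ be a prime with $\height P\leq3$ and $H^i_I(N)_P=0$. Then $H^i_I(N)$ vanishes on an open neighbourhood of $P$.
\end{lemma}
\begin{proof}
We may assume $I\subseteq P$. For $i\leq1$ the set $\Ass H^i_I(N)$ is finite \cite{BF}, so the support is closed. For $i\geq3$ Grothendieck's vanishing theorem \cite[6.1.2]{BS} gives $H^n_I(N)_P=0$ for all $n\geq i$, and we apply Theorem \ref{cd}. So let $i=2$.

\emph{Step 1: We may assume that $Q\wh{S_P}$ is prime for every minimal prime $Q\subseteq P$.}

The henselization $B$ of $S_P$ is excellent, and the completion of an excellent henselian local domain is a domain \cite[18.7.6, 18.9.2]{EGA}. So the minimal primes of $B$ remain prime in $\wh B=\wh{S_P}$. These finitely many ideals are extended from $S'_{P'}$, for some \'etale $S$-algebra $S'$ and some prime $P'$ over $P$ such that $S'_{P'}$ has henselization $B$. Every minimal prime of $S'_{P'}$ is the contraction of one of them. So $(S',P')$ has the required property. Local cohomology commutes with flat base change and $\Spec S'\rt\Spec S$ is open. So we may replace $(S,P)$ by $(S',P')$.

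\emph{Step 2: A decomposition of $N$.}

Let $\Sigma$ be the set of $Q\in\Ass N$ such that $Q\subseteq P$, $\dim S_P/QS_P=3$ and $P$ is minimal over $I+Q$. Primary decomposition gives an exact sequence
\[
0\rt N'\rt N\rt N''\rt0\quad\text{with}\quad\Ass N''=\Sigma,\quad\Ass N'=\Ass N\setminus\Sigma.
\]
It suffices to show that $H^2_I(N')$ and $H^2_I(N'')$ vanish near $P$.

Let $Q\subseteq P$ be a prime in $\Supp N'$. We check that $H^3_I(S/Q)_P=0$. This is clear if $\dim S_P/QS_P\leq2$. Otherwise $Q$ is a minimal prime of $S$, so $Q\in\Ass N'$ and $Q\notin\Sigma$. Then the completion of $S_P/QS_P$ is a three-dimensional domain in which $I$ does not generate an ideal primary to the maximal ideal. In this situation $H^3_I$ vanishes by the Lichtenbaum--Hartshorne theorem \cite[8.2.1]{BS}. A prime filtration now gives $H^3_I(N')_P=0$. As $H^2_I(N)_P=0$, the long exact sequence shows that
\[
H^2_I(N'')_P=0\quad\text{and}\quad H^1_I(N'')_P\rt H^2_I(N')_P\ \text{is surjective.}
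\]

By the choice of $\Sigma$ we have $H^1_I(N'')_P=H^1_{PS_P}(N''_P)$. By Step 1 every associated prime of the completion of $N''_P$ has dimension three. For a finitely generated module over a complete local ring $(T,\mathfrak m)$ with no associated prime of dimension one, $H^1_{\mathfrak m}$ has finite length \cite[9.5.2]{BS}. So $H^1_I(N'')_P$ has finite length, and hence so does $H^2_I(N')_P$.

\emph{Step 3: $H^2_I(N')$ vanishes near $P$.}

Let $\check C$ be the \v Cech complex on generators of $I$. The complex $N'_P\otimes_S\check C$ has no cohomology in degrees $>2$, and $\check C\otimes_SS/I=S/I$. Therefore
\[
H^2_I(N')_P\otimes_SS/I\cong H^2\big((N'_P\otimes_S\check C)\otimes^{\mathbf L}_SS/I\big)\cong H^2(N'_P\otimes^{\mathbf L}_SS/I)=0.
\]
By Nakayama's lemma $H^2_I(N')_P=0$. So $H^n_I(N')_P=0$ for all $n\geq2$, and Theorem \ref{cd} applies.

\emph{Step 4: $H^2_I(N'')$ vanishes near $P$.}

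No prime in $\Sigma$ contains $I$, so $\Gamma_I(N'')=0$. The ideal transform $D=D_I(N'')$ fits in an exact sequence $0\rt N''\rt D\rt H^1_I(N'')\rt0$, and $H^0_I(D)=H^1_I(D)=0$; see \cite[Section 2.2]{BS}. By Step 2 the $S_P$-module $D_P$ is finitely generated. Choose a finitely generated $S$-module $L$ with $N''\subseteq L\subseteq D$ and $L_P=D_P$. As $L/N''$ is $I$-torsion we have $H^2_I(L)\cong H^2_I(N'')$. So $H^n_I(L)_P=0$ for $n\leq2$.

At any prime, the vanishing of $H^n_I(L)$ for all $n\leq2$ is equivalent to the vanishing of $\Ext^n_S(S/I,L)$ for all $n\leq2$, since both say that $I$ has grade at least three on $L$ at that prime. These Ext modules are finitely generated, so the condition is open. Hence $H^2_I(N'')\cong H^2_I(L)$ vanishes near $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
(i) Let $Z$ be the closure of $\Supp H^i_I(N)$ and let $P$ be the generic point of an irreducible component of $Z$. It suffices to show that $P\in\Supp H^i_I(N)$. If $P$ is a maximal ideal then it is an isolated point of $Z$, so it belongs to the dense subset $\Supp H^i_I(N)$. Otherwise $\height P\leq3$. Every neighbourhood of $P$ meets $\Supp H^i_I(N)$, so $H^i_I(N)_P\neq0$ by Lemma \ref{three}.

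(ii) By \ref{supp} we may assume that $S$ is complete, and hence excellent. Let $x_1,\ldots,x_m$ generate its maximal ideal. Each $S_{x_l}$ is excellent of dimension at most four. By (i), $\Supp H^i_I(N)$ has finitely many minimal elements in each $\Spec S_{x_l}$. These open sets cover the punctured spectrum. So $\Supp H^i_I(N)$ has finitely many minimal elements and is closed.
\end{proof}

\end{document}
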